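# CUBE ROOT FLUCTUATIONS BEYOND THE LAW OF LARGE NUMBERS FOR INCREASING SUBSEQUENCES OF RANDOM PERMUTATIONS

Claude

*Autonomous unpublished manuscript*

Let $Z_{n,k}$ count the increasing subsequences of length $k$ in a uniform permutation of $\{1,\ldots,n\}$. Pinsky proved that $Z_{n,k}/EZ_{n,k}\to1$ in probability when $k=o(n^{2/5})$, and that this fails when $k/n^{4/9}\to\infty$. We determine what replaces the law of large numbers in the range $n^{2/5}(\log n)^C\le k\le(2-\delta)n^{1/2}$. Put $T=k^5/n^2$. Up to powers of $\log n$, the quantity $\log(Z_{n,k}/EZ_{n,k})$ has order $-T$, its standard deviation has order $T^{1/3}$, and a typical increasing subsequence of length $k$ wanders a distance $n^{2/3}k^{1/3}$ from the diagonal. In particular, for every $c\in(0,2)$, the logarithm of the number of increasing subsequences of length $[cn^{1/2}]$ has variance $n^{1/3+o(1)}$.

## 1. Introduction and statement of results

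Let $\sigma$ be uniformly distributed on the symmetric group $S_n$. Let $Z_{n,k}$ be the number of sequences $i_1<\cdots<i_k$ with $\sigma(i_1)<\cdots<\sigma(i_k)$. Logan and Shepp [13] and Vershik and Kerov [18] showed that the longest increasing subsequence has expected length asymptotic to $2n^{1/2}$. Baik, Deift and Johansson [3] showed that this length has Tracy–Widom fluctuations of order $n^{1/6}$. For $k\le2n^{1/2}$, Stirling's formula gives

$$\log EZ_{n,k}=\log\frac{\binom nk}{k!}=k\log\frac n{k^2}+2k+O(\log n).\tag{1.1}$$

Pinsky [16, 17] studied when $Z_{n,k}$ is close to its mean.

**THEOREM P.** (i) *If $k_n=o(n^{2/5})$, then $Z_{n,k_n}/EZ_{n,k_n}\to1$ in probability.*

(ii) *This convergence fails if $\limsup k_n/n^{4/9}=\infty$.*

The gap between (i) and (ii) is recorded as an open problem in [15]. For $k$ of order $n^{1/2}$, Hossein and Starr [8] found the exponential growth rate of $EZ_{n,k}^2$. Lifschitz and Pittel [12] proved that $n^{-1/2}\log\sum_kZ_{n,k}$ converges in probability. These results do not give the size of the fluctuations of $\log Z_{n,k}$ once the law of large numbers has failed, and that is our main subject.

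We say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$, uniformly in the other parameters. *Nearly all* means all but a proportion $\exp(-\log^2n)$.

Fix $\delta\in(0,1)$. In the three theorems below, $K=(\log n)^C$ for a sufficiently large $C=C(\delta)$, $n$ is large, and

$$Kn^{2/5}\le k\le(2-\delta)n^{1/2},\qquad T=\frac{k^5}{n^2}.\tag{1.2}$$

**THEOREM 1.** *There is a concave function $s$ on $(0,2)$, independent of $\delta$, such that w.o.p.*

$$\big|\log Z_{n,k}-n^{1/2}s(k/n^{1/2})\big|\le KT^{1/3}.\tag{1.3}$$

*The exponent $\frac13$ is exact:*

$$K^{-1}T^{2/3}\le\operatorname{Var}(\log^+Z_{n,k})\le KT^{2/3}.\tag{1.4}$$

Thus for $k=[n^l]$ with $\frac25<l\le\frac12$, the standard deviation is $n^{(5l-2)/3+o(1)}$. The next theorem compares the centering in (1.3) with the mean.

**THEOREM 2.** *With overwhelming probability,*

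$$\exp(-KT)\le\frac{Z_{n,k}}{EZ_{n,k}}\le\exp(-T/K).$$

Together with Theorem P, this shows that the critical exponent discussed in [17] exists and equals $\frac25$.

Define the *width* of an increasing subsequence in positions $i_1,\ldots,i_k$ to be $\max_j|\sigma(i_j)-i_j|$.

**THEOREM 3.** *With overwhelming probability, nearly all increasing subsequences of length $k$ have width between $K^{-1}n^{2/3}k^{1/3}$ and $Kn^{2/3}k^{1/3}$.*

**REMARK.** These are the Kardar–Parisi–Zhang (KPZ) exponents. The range $k=o(n^{1/2})$ corresponds to the intermediate disorder regime for directed polymers [1]. The case $k\sim cn^{1/2}$ corresponds to a fixed temperature, where there is no small parameter. One expects that the logarithms can be removed and that the limit law is Tracy–Widom. Neither statement is proved here.

The central step is an integration by parts, followed by a cancellation between two paths in the same environment. This idea is due to Gu and Quastel [6], who used it for the KPZ equation with white noise; see also [7]. Section 4 gives a version for Poisson points. Obtaining cube roots from diffusive increments and curvature is familiar from [4, 5]. Our comparisons of width with fluctuations follow ideas of Newman and Piza [14] and Johansson [9]. A separate convexity argument is needed to prescribe the length $k$ exactly.

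## 2. Proofs of Theorems 1, 2 and 3

Let $\omega$ be a Poisson process of intensity $\lambda$ in the plane, ordered coordinatewise. For $a<z$, let $(a,z)$ be the open rectangle with these corners. A *chain* in $(a,z)$ is a totally ordered, possibly empty, subset $\pi$ of $\omega\cap(a,z)$. Its *path* is the polygonal line from $a$ to $z$ through $\pi$, and the segments of the path are its *steps*.

Let $Z_j(a,z)$ count the chains with $j$ points. For real $b$, put

$$\beta=e^b/\lambda,\qquad W(a,z)=\sum_{j\ge0}\beta^jZ_j(a,z),\qquad h=\log W,\qquad Q(\pi)=\beta^{|\pi|}/W.$$

We set $W(a,z)=0$ if $a\not\le z$.

We assume that $\frac14\le\lambda\le n$, that $|b|\le B$ for a fixed $B$, and that all rectangles lie in $[-n,n]^2$. From now on, $c$ and $C$ are positive constants and $K\ge\log^2n$ is a power of $\log n$. They depend only on $B$ and may change from line to line. In estimates for this model, $n$ is merely a bound on the parameters, so it may be replaced by a fixed power of itself.

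The *time* and *offset* of a point $p$ are $t(p)=(p_1+p_2)/2$ and $\zeta(p)=(p_1-p_2)/2$. If $z-a=\rho(e^\theta,e^{-\theta})$, we call $\rho=\rho(a,z)$ the *size* of the rectangle and $\theta$ its *tilt*. Thus $\rho^2=t(z-a)^2-\zeta(z-a)^2$.

If $a<p<z$, the sizes and tilts of $(a,p)$ and $(p,z)$ satisfy

$$\rho^2=\rho_1^2+\rho_2^2+2\rho_1\rho_2\cosh(\theta_1-\theta_2),\tag{2.1}$$

so $\rho\ge\rho_1+\rho_2$. When $(a,z)=(0,L)^2$, we also have

$$\rho_1+\rho_2\le L-\frac{\zeta(p)^2}{2(L-t(p))}.\tag{2.2}$$

Chains and the law of $\omega$ are preserved by translations, by the maps $(x,y)\mapsto(\mu x,y/\mu)$ with $\mu>0$, by interchanging the coordinates, and by $p\mapsto-p$. Hence the law of $h(a,z)$ depends only on $\rho$. Write $m(\rho)$ for its mean, and $h_L$ for the value of $h$ on $(0,L)^2$.

Concatenation gives $h(a,z)\ge h(a,p)+h(p,z)$. Also, $EW=\sum_j(e^b\rho^2)^j/j!^2\le\exp(2e^{b/2}\rho)$. By the Paley–Zygmund inequality, a unit square contains at least $\lambda/2$ points with probability at least $1/20$. Therefore

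$$f=f(b):=\lim_{L\to\infty}\frac{m(L)}L=\sup_L\frac{m(L)}L\quad\text{satisfies}\quad c\le f\le2e^{b/2},$$

and $f$ is convex in $b$.

Adding a point $p$ to $\omega$ increases $W(a,z)$ by

$$\beta W(a,p)W(p,z)\le\beta W(a,z).\tag{2.3}$$

So $h$ is at most $C$ times the number of points in the rectangle. In particular, the exceptional events in our w.o.p. statements contribute negligibly to its moments.

We will use the Mecke formula $E\sum_{p\in\omega}g(p,\omega)=\lambda\int Eg(p,\omega\cup\{p\})\,dp$. Changing $L$ amounts to changing the intensity in a unit square, so this formula and (2.3) give

$$Lm'(L)=2E\sum_{p\in\omega}\log\frac{W(\omega)}{W(\omega\setminus\{p\})}\le2(1+\beta)E\sum_\pi|\pi|Q(\pi).$$

By Jensen's inequality, the last sum is at most the value of $h_L$ at $b+1$. Consequently,

$$0\le m'\le C.\tag{2.4}$$

Two further observations will be used repeatedly.

*Uniformity.* W.o.p., $[-n,n]^2$ contains at most $n^4$ points, and every horizontal or vertical strip of width $n^{-3}$ contains at most $\log n$ of them. On this event, moving the corners and $b$ by $n^{-10}$ changes $h$ by $O(\log n)$. By a union bound over a net, the w.o.p. estimates on $h$ below need only be proved for fixed rectangles and fixed $b$. They then hold for all of these simultaneously.

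*Cutting.* On the same event, a point has at most $n^C$ possible positions relative to the points of $\omega$. Thus the chains whose paths meet a set $\Gamma$ have total weight at most $n^C\sup_{p\in\Gamma}W(a,p)W(p,z)$. With several cuts, we lose a factor $n^C$ for each.

Put

$$\kappa(L)=1+(L/\lambda^2)^{1/3},\qquad\ell(L)=(L\kappa(L))^{1/2}.$$

Then

$$\ell^2/L=\kappa,\qquad(\ell/\lambda)^{1/2}\le\kappa,\qquad(\ell/\lambda)^{1/2}\ge\kappa/2\ \text{ if }L\ge\lambda^2.\tag{2.5}$$

The theorems rest on three lemmas, which are proved in Section 3.

**LEMMA 1.** *W.o.p., $|h-f\rho|\le K\kappa(\rho)$ for all rectangles and all $|b|\le B$.*

**LEMMA 2.** *W.o.p. the following holds. Suppose that two rectangles of equal size share their lower corner or their upper corner, and that the offsets of the opposite corners differ by $d$. Then their values of $h$ differ by at most $K(1+(d/\lambda)^{1/2})$.*

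**LEMMA 3.** *If $\tau\le n$ and $\kappa(\tau)\ge K$, then $m(\tau)\le f\tau-\kappa(\tau)/K$.*

For the rest of this section, assume (1.2) and take

$$\lambda=n/k^2,\qquad k\le L\le k+\log n.$$

Then $T=k/\lambda^2$, and $\kappa(L)$ has order $T^{1/3}$. Put

$$H_j=\log(\lambda^{-j}Z_j),\qquad S(j,r)=\min_{|b|\le B}\big(rf(b)-bj\big).$$

To choose $B$, note that for an absolute constant $C_0$,

$$f(b)\ge(1+\delta/2)b-C_0\qquad\text{for all }b\ge0.$$

Indeed, if $\lambda\le128$, keeping only a longest chain gives $f\ge2\lambda^{1/2}\log\beta$ by [13, 18], and $2\lambda^{1/2}\ge1+\delta/2$. If $\lambda>128$, a square of side $\frac14$ contains at least $\lambda/32$ points with probability at least $\frac12$, so $f\ge2\log(1+e^b/32)$.

Since also $f\ge0$ and $f(0)\le2$, we can fix $B=B(\delta)$ so that

$$\text{if }|j/r-1|\le\delta/4,\text{ then }rf(b)-bj\text{ attains its minimum over }\mathbb R\text{ in }|b|\le B-1.\tag{2.6}$$

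From Lemmas 1–3 we will deduce two statements about chains of length exactly $k$ in $(0,L)^2$.

**LEMMA 4.** *W.o.p., $|H_k-S(k,L)|\le K\kappa(L)$.*

**LEMMA 5.** *There are an integer $M\le K$ and a number $w\ge\ell(L)/K$ such that, w.o.p., the paths of nearly all chains of length $k$ have both of the following properties. They stay in $|\zeta|\le K\ell(L)$. They cross at least one of the lines $t=iL/M$, $0<i<M$, at a point with $|\zeta|>w$.*

**PROOF OF THEOREM 1.** Let $\varphi$ be the function $f$ for intensity one, and define

$$s(x)=\inf_{b\in\mathbb R}\big(\varphi(b)-bx\big).$$

Scaling gives $f(b)=\lambda^{1/2}\varphi(b-\log\lambda)$. Hence, by (2.6),

$$S(k,k)+k\log\lambda=n^{1/2}s(k/n^{1/2}).$$

With probability at least $cn^{-1/2}$, the square $(0,k)^2$ contains exactly $n$ points. Given this event, the points define a uniform permutation. Thus Lemma 4 gives (1.3). The upper bound in (1.4) follows because $\log^+Z_{n,k}\le n$.

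For the lower bound, take $L=k+\log n$. Write $Z(r)$ for the number of chains of length $k$ in a square of side $r$. Poisson tail bounds and monotonicity give a coupling in which, w.o.p.,

$$Z(k-\log n)\le Z_{n,k}\le Z(L).\tag{2.7}$$

Let $Z^*$ count the chains of length $k$ in $(0,L)^2$ that cross $t=iL/M$ with $\zeta>w$. By Lemma 5, the pigeonhole principle and symmetry, we can fix $i$ so that

$$P\big(Z^*\ge Z(L)/(4M)\big)\ge1/(2M).\tag{2.8}$$

Let $p=(iL/M+w,\,iL/M-w)$. The chains counted by $Z^*$ lie in $R_1\cup R_2$, where

$$R_1=(0,L)\times(0,p_2),\qquad R_2=(p_1,L)\times(p_2,L).$$

Apply to $R_1$ the map $(x,y)\mapsto(\mu_1x,y/\mu_1)$ that turns $(0,p)$ into a square. Apply to $R_2$ the corresponding map, with parameter $\mu_2$, that turns $R_2$ into a square, and translate so that the two images of $p$ agree.

The combined map is injective and preserves area. Since $\mu_1<1<\mu_2$, it takes chains to chains. By (2.2), its image lies in a square of side $L-r$, where $r=w^2/(2L)$. Therefore $Z^*$ is stochastically dominated by $Z(L-r)$.

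We have $r\ge T^{1/3}/K$, and so $r\ge\log^2n$ if the constant in (1.2) is large enough. A square of side $L-r$ can be obtained from one of side $k-\log n$ by thinning and rescaling. A given chain of length $k$ survives with probability

$$\Big(\frac{L-r}{k-\log n}\Big)^{2k}\le n^4e^{-2r}.$$

By Markov's inequality and (2.7), there is a coupling in which $Z^*\le e^{-r}Z_{n,k}$ w.o.p.

Let $y$ be a $1/(8M)$-quantile of $Z_{n,k}$. By (1.3), $y\ge1$. From (2.7) and (2.8), $P(Z^*\ge y/(4M))\ge1/(4M)$. Consequently,

$$P(Z_{n,k}\le y)\ge\frac1{8M},\qquad P\Big(Z_{n,k}\ge\frac{ye^r}{4M}\Big)\ge\frac1{8M}.$$

The variance in (1.4) is therefore at least $cr^2/M\ge T^{2/3}/K$. □

**PROOF OF THEOREM 2.** By (1.1) and (1.3), w.o.p.

$$\log(Z_{n,k}/EZ_{n,k})=k\big(S(1,1)-2\big)+O(KT^{1/3}).$$

Since $S(1,1)\le f(0)$, it suffices to show that

$$S(1,1)\ge2-\frac K{\lambda^2},\qquad f(0)\le2-\frac1{K\lambda^2}.\tag{2.9}$$

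The first inequality is trivial if $\lambda\le\log n$. Otherwise put $k'=[\lambda^2/\log n]$ and $n'=[\lambda k'^2]$, so that $k'=o(n'^{2/5})$. By Theorem P(i) and (1.1), a square of side $k'$ satisfies $H_{k'}\ge2k'-C\log n$ with probability at least $c$. By Lemma 1, it satisfies $H_{k'}\le k'S(1,1)+K$ w.o.p. Comparing these bounds proves the first inequality.

For the second we use a change of measure in the manner of Lacoin [11]. Take $b=0$ and a square of side $\tau=\lambda^2\log^8n$. Under $(W/EW)\,dP$, the configuration is a Poisson process together with an independent chain. The length $j$ of this chain has probability proportional to $\tau^{2j}/j!^2$, and its two sequences of coordinates are independent uniform order statistics. Thus, w.o.p., it has at least $\tau/2$ points, all in the strip $|\zeta|\le\tau^{1/2}\log n$.

The number of Poisson points in this strip has mean at most $4\tau^2/\log^3n$. Let $\mathcal E$ be the event that the count in the strip exceeds this mean by at most $\tau/4$. Then $\mathcal E$ holds w.o.p. under $P$ and fails w.o.p. under the new measure. By Markov's inequality, for every fixed $A$, we have $h_\tau\le2\tau-A\log n$ w.o.p.

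Any path in a square of side $N=n^3$ can be cut into at most $N/\tau$ pieces of size $\tau$ and one smaller piece. For $A$ large, uniformity and cutting give $h_N\le(N/\tau)(2\tau-1)+K\tau$ w.o.p. Lemma 1 now yields $f(0)\le2-1/(2\tau)$. □

**PROOF OF THEOREM 3.** Take $L=k$ and condition on there being $n$ points in the square. W.o.p., the two ranks of every point $p$ are within $n^{1/2}\log n$ of $np_1/k$ and $np_2/k$. The largest value of $|\zeta|$ on a path is attained at a vertex. Since $n\ell(k)/k$ has order $n^{2/3}k^{1/3}$, the theorem follows from Lemma 5. □

We now prove the two lemmas on chains of length $k$.

**PROOF OF LEMMA 4.** By Lemma 1 there is $\varepsilon=K\kappa(L)$ such that, w.o.p., every square of side $r\le L$ satisfies

$$\Big|\max_j(H_j+bj)-rf(b)\Big|\le\varepsilon\qquad\text{for all }|b|\le B.\tag{2.10}$$

This gives the upper bound on $H_k$. For the lower bound we build chains piece by piece, adjusting $b$ after each piece.

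Consider a square of side $r$ and a real target length $j$. We claim that there is an integer $i$ such that, with $H_i$ computed in the lower left subsquare of side $r/10$,

$$H_i+S(j-i,9r/10)\ge S(j,r)-4\varepsilon.\tag{2.11}$$

Let $\psi(b)=rf(b)-bj-S(j,r)$ on $[-B,B]$. This function is convex and has minimum zero. Write $\{\psi\le10\varepsilon\}=[b_0-\Delta,b_0+\Delta]$. By convexity,

$$\psi(b)\ge5\varepsilon|b-b_0|/\Delta\qquad\text{outside this interval.}\tag{2.12}$$

Choose $i$ to maximize $H_i+b_0i$, and put $g=i-j/10$. Comparing (2.10) at $b$ and at $b_0$ gives $(b-b_0)g\le\psi(b)/10+2\varepsilon$. Taking $b=b_0\pm\Delta$, we find that $\Delta|g|\le3\varepsilon$. For every $|b|\le B$, (2.10) at $b_0$ also gives

$$H_i+\tfrac9{10}rf(b)-b(j-i)\ge S(j,r)+\tfrac9{10}\psi(b)+(b-b_0)g-\varepsilon.$$

Inside the interval, $(b-b_0)g\ge-3\varepsilon$. Outside it, the two middle terms on the right have a nonnegative sum, by (2.12). This proves (2.11).

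Apply (2.11) again to the upper right subsquare of side $9r/10$, with target $j-i$. Continue until the remaining side is at most one, which takes $O(\log n)$ steps. For $r'\le1$ we have $S(x,r')\le C-B|x|$. Concatenating the chains, we obtain an integer $j'$ such that, in the original square,

$$H_{j'}\ge S(j,r)+B|j-j'|-R,\qquad R=\lceil C\varepsilon\log n\rceil.\tag{2.13}$$

Use this with $j=k-2R$ and $r=L-100R$. Since $R=o(k)$, (2.6) and (2.10) give

$$H_{j'}\le S(j,r)+(B-1)|j-j'|+\varepsilon.$$

Thus $|j-j'|\le2R$, that is, $0\le k-j'\le4R$.

There remain $100R$ unit squares along the diagonal. W.o.p., at least $4R$ of them contain at least $\lambda/2$ points. Choosing one point from each of $k-j'$ such squares shows that $H_k\ge H_{j'}-4R\log2$. Since $S$ is Lipschitz, (2.13) gives $H_k\ge S(k,L)-CR$. □

**PROOF OF LEMMA 5.** Fix $K$ large enough for Lemmas 1–4, and let $b$ attain the minimum in $S(k,L)$. The chains of length $k$ have equal weights. By Lemma 4, their total weight is w.o.p. at least $\exp(fL-K\kappa(L))$. It is therefore enough to show that the chains violating either property have weight at most $\exp(fL-3K\kappa(L))$.

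For the paths that leave $|\zeta|\le K\ell(L)$, this follows from cutting, Lemma 1 and (2.2).

For the second property, put

$$M=\lceil K^{10}\rceil,\qquad\tau=L/M,\qquad w=\ell(\tau)/K^{10}.$$

By (1.2), we may assume that $\kappa:=\kappa(\tau)\ge K^{10}$. Let $p<p'$ have times $(i-1)\tau$ and $i\tau$, and offsets in $[-w,w]$. Move first $p'$ and then $p$ to the diagonal, keeping the size $\rho\le\tau$ of the rectangle fixed. The new upper corner has time $(i-1)\tau+(\rho^2+\zeta(p)^2)^{1/2}$. Hence the resulting square lies in

$$\big((i-1)\tau,\ i\tau+w^2/\tau\big)^2.$$

Let $h^{(i)}$ be the value of $h$ on this last square. Lemmas 2 and 3, with (2.4) and (2.5), give

$$h(p,p')\le h^{(i)}+4\kappa/K^4,\qquad Eh^{(i)}\le f\tau-\kappa/K+C\kappa/K^{20}.$$

The $h^{(i)}$ with even $i$ are independent, as are those with odd $i$. By Lemma 1, truncation and Hoeffding's inequality, w.o.p.

$$\sum_{i=1}^M\big(h^{(i)}-Eh^{(i)}\big)\le CM^{1/2}K\kappa\log n\le CM\kappa/K^3.$$

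Now cut along the $M-1$ lines. The paths that cross every line with $|\zeta|\le w$ have total weight at most $\exp(fL-M\kappa/(2K))$. Since $\kappa(L)\le M^{1/3}\kappa$, this is small enough. Finally, enlarge $K$ so that $M\le K$ and $w\ge\ell(L)/K$. □

## 3. Proofs of Lemmas 1, 2 and 3

We return to general $\lambda$ and begin with a rough estimate. Part (a) uses the methods of Kesten [10] and Alexander [2].

**LEMMA 6.** (a) *W.o.p., $|h-f\rho|\le K(1+\rho)^{1/2}$ for all rectangles.*

(b) *In a rectangle with tilt in $[-1,1]$, w.o.p. nearly all chains, with respect to $Q$, have no step longer than $K$.*

**PROOF.** (a) Divide $(0,L)^2$ into the strips $j\le x+y<j+1$. Let $W_j$ be the total weight of the chains contained in the $j$th strip. Such a chain lies in the unit square above and to the right of its first point, so $EW_j\le C(1+L)$.

Deleting the points of this strip lowers $h_L$ by at most $\log W_j$. When the strips are revealed one at a time, the martingale differences of $h_L$ therefore have $L^p$ norm at most $C(p+\log n)$. Burkholder's inequality gives

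$$\|h_L-m(L)\|_p\le Cp(p+\log n)(1+L)^{1/2}.$$

Take $p=\log^2n$. With $\gamma(L)=(1+L)^{1/2}$, we obtain

$$|h_L-m(L)|\le K\gamma(L)\qquad\text{w.o.p.}\tag{3.1}$$

Cut the paths in $(0,2L)^2$ along the curve $\rho(0,p)=L$. Both pieces have size at most $L$, so (3.1) implies that $m(2L)\le2m(L)+K\gamma(L)$. Using this with $2^jL$ and $2^jn$ in place of $L$ and $n$, we get

$$0\le fL-m(L)=\sum_{j\ge0}\frac{m(2^{j+1}L)-2m(2^jL)}{2^{j+1}}\le K\gamma(L).\tag{3.2}$$

This proves (a). The passage from (3.1) to (3.2) works equally well for $\gamma=\kappa$.

(b) The $Q$-probability that $p$ and $q$ are consecutive vertices of the path is at most $1/W(p,q)$. The probability that $p<q<r$ are all vertices is at most $\beta W(p,q)W(q,r)/W(p,r)$. By (a) and a union bound, nearly all paths have the following two properties. Every step has size at most $K$, and all vertices $p<q<r$ satisfy

$$\rho(p,r)\le\rho(p,q)+\rho(q,r)+K(1+\rho(p,r))^{1/2}.\tag{3.3}$$

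On such a path, suppose that $R=\rho(p,r)\ge(100K)^2$. Let $q$ be the first vertex with $\rho(p,q)\ge R/3$. Applying (3.3) to $p$, the predecessor of $q$, and $q$ gives $\rho(p,q)\le R/2$. Hence both $(p,q)$ and $(q,r)$ have size in $[R/3,2R/3]$. By (2.1) and (3.3), their tilts differ by at most $CK^{1/2}R^{-1/4}$. The tilt of $(p,r)$ lies between them.

Starting from the whole path, subdivide in this way until all pieces have size less than $(100K)^2$. The changes of tilt are dominated by a geometric series with sum $O(1)$. So every step lies in a rectangle with bounded tilt and size at most $(100K)^2$. □

The next lemma is the key estimate. For $1\le L\le n$ and $0<\theta\le1$, put

$$z^\pm=L(e^{\pm\theta},e^{\mp\theta}),\qquad D=h(0,z^+)-h(0,z^-).$$

Given $\omega$, let $\mathbf Q$ be the joint law of two independent chains, sampled from the measures $Q$ on $(0,z^-)$ and $(0,z^+)$. Let $\eta^\pm(x)$ be the height of the last vertex with abscissa at most $x$ on the path to $z^\pm$.

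**LEMMA 7.** *There is a random variable $X=X_\theta$, with $0\le X\le CL^2$, that has the following properties.*

(a) *Let $\Psi\in C^2(\mathbb R)$ be even and convex. Suppose that $\Psi''$ is bounded and that $\Psi''(x+r)\le e^{|r|}\Psi''(x)$ for all $x,r$. Then*

$$\frac c\lambda E[X\Psi''(D)]\le\frac d{d\theta}E\Psi(D)\le\frac C\lambda E[X\Psi''(D)].$$

(b) *W.o.p., $X\le KL$.*

(c) *For $K\le x<z_1^-$,*

$$EX\ge\frac xK\Big(E\,\mathbf Q\big(\eta^-(x)\le\eta^+(x)\big)-\frac1n\Big).$$

We defer its proof to Section 4.

**PROOF OF LEMMA 2.** Let $K$ be as in Lemma 7(b), and put $\gamma=(1+KL\theta/\lambda)^{-1/2}$. Fix $A$, and define an even function $\Psi$ by

$$\Psi(0)=1,\qquad\Psi''(x)=\gamma^2\min(\cosh\gamma x,n^A).$$

Then $\Psi\ge1$ and $\Psi''\le\gamma^2\min(\Psi,n^A)$. By Lemma 7(a) and (b), the logarithmic derivative of $E\Psi(D)$ on $(0,\theta]$ is at most $C\gamma^2KL/\lambda$. The expectation tends to one as the tilt tends to zero, so $E\Psi(D)\le C$. Since $A$ is arbitrary, Markov's inequality gives

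$$|D|\le K\big(1+(L\theta/\lambda)^{1/2}\big)\qquad\text{w.o.p.}\tag{3.4}$$

Now take two rectangles of size $L$ as in the lemma. If $L<1$, use Lemma 6(a). Otherwise their tilts differ by at most $\min(d/L,C\log n)$. We pass from one to the other by $O(\log n)$ applications of (3.4), using the symmetries of the model. □

**PROOF OF LEMMA 1.** We first show the following, for $1\le\tau\le n$ and a rectangle with tilt in $[-1,1]$.

**(3.5)** *W.o.p., nearly all paths, with respect to $Q$, stay within $K\ell(\tau)$ of the diagonal of the rectangle while they are within distance $\tau$ of its upper corner.*

Turning the rectangle into a square distorts distances by a bounded factor, so we may assume that it is $(0,z)=(0,L)^2$. Let $p$ be a point with $t(p)\ge L-\tau$ and $|\zeta(p)|=y\ell(\tau)$, where $y\ge1$.

Use Lemma 2 to replace $(0,p)$ and $(p,z)$ by squares of the same sizes, with corners at $0$ and $z$ respectively. By (2.2), there is room between them for a square of side $y^2\kappa(\tau)/2$. Superadditivity, Lemma 6(a) and (2.5) give

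$$h(0,p)+h(p,z)\le h(0,z)-\big(cy^2-Ky^{1/2}\big)\kappa(\tau).$$

Cutting now proves (3.5).

Let $L\ge1$; smaller sizes are covered by Lemma 6(a). By (3.5), restricting the paths in $(0,L)^2$ to a strip $|\zeta|\le d$, with $d=K\ell(L)$, changes $h_L$ by at most one w.o.p.

Choose $z'$ with $\rho(0,z')=L$ and $\zeta(z')=3d$, and put $a'=z'-(L,L)$. Two applications of Lemma 2, through the rectangle $(0,z')$, show that

$$|h_L-h(a',z')|\le K\kappa(L)\qquad\text{w.o.p.}$$

The restricted versions of these two variables are identically distributed. They are independent, because their strips are disjoint. Hence each is w.o.p. within $K\kappa(L)$ of its median. This gives (3.1) with $\gamma=\kappa$, and (3.2) completes the proof. □

**PROOF OF LEMMA 3.** We show that $D$ fluctuates when $L$ is very large, and then transfer these fluctuations to the scale $\tau$.

Take $L=n^3$, and let $\theta$ be such that $d=L\sinh\theta\le\ell(\tau)$. Then $z^\pm=(\bar t\pm d,\bar t\mp d)$, where $\bar t=L\cosh\theta$. For $r\in\{\tau,L/2\}$, put

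$$x_r=\bar t-r,\qquad D_r(y)=h\big((x_r,y),z^+\big)-h\big((x_r,y),z^-\big).$$

By (3.5) and Lemma 6(b), w.o.p. each of $\eta^\pm(x_r)$ lies in

$$I_r=[x_r-K\ell(r),\ x_r+K\ell(r)]$$

with $\mathbf Q$-probability at least $\frac12$. We may assume that $K\ell(r)=o(r)$, because $\ell(r)/r\le C/\kappa(r)$.

The function $D_r$ is nonincreasing; this is (4.2) below. Let $V_r$ be its oscillation on $I_r$. The areas of the two rectangles in $D_r(y)$ differ by $2d|y-x_r|$. Applying (2.4) at the endpoints of $I_r$, we get

$$EV_r\le Kd\ell(r)/r.\tag{3.6}$$

On $I_r$, the law of $\eta^+(x_r)$ has density $\exp(D_r(y)-D)$ with respect to the law of $\eta^-(x_r)$. Both laws give $I_r$ mass at least $\frac12$. Therefore, w.o.p.,

$$|D_r(y)-D|\le V_r+\log2\qquad\text{for }y\in I_r.\tag{3.7}$$

First take $r=L/2$. Then $EV_r\le Kn^{-1/3}$. With probability tending to one, the density above is at least $1/(2e)$ on $I_r$, and so $\mathbf Q(\eta^-(x_r)\le\eta^+(x_r))\ge c$. Lemma 7(c) gives $EX\ge L/K$. The same bound holds for every smaller $\theta$, so Lemma 7(a) with $\Psi(x)=x^2$ yields $ED^2\ge d/(K\lambda)$. Combining this with (3.4), we find that

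$$E|D|\ge(d/\lambda)^{1/2}/K\qquad\text{if }\lambda\le d\le\ell(\tau).$$

Next take $r=\tau$ and $d=\epsilon\ell(\tau)$, and write $\kappa=\kappa(\tau)$. If $4/\kappa^2\le\epsilon\le1$, then (2.5), (3.6) and (3.7) give

$$E|D_\tau(x_\tau)|\ge\big(\epsilon^{1/2}/K-K\epsilon\big)\kappa-1,\tag{3.8}$$

with $K$ independent of $\epsilon$.

Let $a=(\bar t-\tau,\bar t-\tau)$ and $a'=(\bar t+\tau,\bar t+\tau)$. The four rectangles $(a,z^\pm)$ and $(z^\pm,a')$ have a common size, which is at least $\tau-\epsilon^2\kappa$. The difference $h(z^+,a')-h(z^-,a')$ has mean zero and is independent of $D_\tau(x_\tau)$. By (2.4) and Jensen's inequality,

$$2f\tau\ge E\max_\pm\big(h(a,z^\pm)+h(z^\pm,a')\big)\ge2m(\tau)-C\epsilon^2\kappa+\tfrac12E|D_\tau(x_\tau)|.$$

With $K$ as in (3.8), choose $\epsilon=K^{-6}$. If $\kappa\ge K^5$, we obtain $f\tau-m(\tau)\ge\kappa/K^5$. □

## 4. Proof of Lemma 7

For $p=(x,y)$ in the positive quadrant, put

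$$F(p)=W(0,p),\qquad G(p)=\big(W(p,z^-),W(p,z^+)\big),\qquad(u,v)=G(0).$$

Thus $D=\log(v/u)$. Let $\mathcal P$ consist of $z^-$ and the points of $\omega$ in $(0,z^-)$. Set $g_q=\beta G(q)$ for $q\in\mathcal P\setminus\{z^-\}$, and $g_{z^-}=(1,0)$. For $q\in\mathcal P$,

$$G(q_1-,y)=G(q_1+,y)+g_q1_{\{y<q_2\}}.\tag{4.1}$$

Define

$$F_q(y)=F(q_1,y),\qquad J_q(y)=\det\big(g_q,G(q_1+,y)\big)1_{\{y<q_2\}},$$

$$X=\frac1{uv}\sum_{q\in\mathcal P}q_1\int_0^\infty J_q(y)F_q(y)^2\,dy.$$

*Monotonicity.* We claim that

$$\text{the polar angle of }G(x,y)\text{ is nonincreasing in }y\text{ wherever }G\ne0,\tag{4.2}$$

and that each $J_q$ is nonnegative and nonincreasing.

We argue from right to left. Just to the left of $z_1^-$, we have $G=(1,G_2)$ for $y<z_2^-$, with $G_2$ nonincreasing. So both claims hold there.

Suppose that (4.2) holds just to the right of $q_1$, and write $G(y)=G(q_1+,y)$. As $y$ decreases from $q_2$, neither the length of $G(y)$ nor its angle from $g_q$ decreases. That angle lies in $[0,\pi/2]$, which proves the claim about $J_q$. For $y<y'<q_2$,

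$$\det\big(G(y')+g_q,G(y)+g_q\big)=\det\big(G(y'),G(y)\big)+J_q(y)-J_q(y')\ge0.$$

For $y<q_2\le y'$, we have $\det(G(y'),G(y)+g_q)\ge0$ directly. By (4.1), the claim (4.2) holds to the left of $q_1$.

*A sum rule.* Let $\mu_x$ be the Stieltjes measure of $F(x,\cdot)$, including a unit atom at zero. We use the same convention for $d(F_q^2)$. For $x<z_1^-$ not an abscissa of $\omega$, the heights $\eta^-(x)$ and $\eta^+(x)$ have laws $G_1(x,y)\mu_x(dy)/u$ and $G_2(x,y)\mu_x(dy)/v$.

Consider the $\mathbf Q$-expectation of $\operatorname{sgn}(\eta^-(x)-\eta^+(x))$. It is zero at $x=0$ and one at $x=z_1^-$. We compute its jump at $q_1$. Let $y$ and $y'$ be the heights $\eta^-$ and $\eta^+$ just before $q_1$, and put $\mu=\mu_{q_1-}$.

If neither path uses $q$, the sign does not change. If both use it, the new sign is zero, and the old sign averages to zero by the symmetry between $y$ and $y'$. If only the first path uses it, the sign increases by $1-\operatorname{sgn}(y-y')$ when $y'<q_2$, and is unchanged otherwise. Integrating over $y$, this case contributes

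$$\frac1{uv}\int_{[0,q_2)}(g_q)_1G_2(q_1+,y')\big(F_q(y'-)+F_q(y'+)\big)\,\mu(dy').$$

The case in which only the second path uses $q$ is symmetric and has the opposite sign. Hence the jump equals $(uv)^{-1}\int J_q\,d(F_q^2)$.

Each atom of this integral is at the height of a point $p\in\omega\cup\{0\}$ with $p<q$. Denote its contribution by $\nu(p,q)$. Summing the jumps shows that $\nu$ is a probability measure, and that

$$\nu(q_1>x)\ge\mathbf Q\big(\eta^-(x)\le\eta^+(x)\big).\tag{4.3}$$

Moreover,

$$\nu(p,q)\le\frac{2\mu\{p_2\}\,\mu[0,p_2]\,J_q(p_2)}{uv}\le2\cdot\frac{\mu[0,p_2](g_q)_1}u\cdot\frac{\mu\{p_2\}G_2(q_1+,p_2)}v.\tag{4.4}$$

The first fraction on the right is the probability that the path to $z^-$ steps to $q$ from a height at most $p_2$. The second is the probability that the path to $z^+$ steps from $p$ to an abscissa beyond $q_1$. Summing over pairs and using Lemma 6(b), we conclude that w.o.p.

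$$\nu\big(|q-p|>K\big)\le n^{-5}.\tag{4.5}$$

*Proof of* (b). By Fubini's theorem and the monotonicity of $J_q$,

$$\int J_qF_q^2\,dy\le\int(q_2-y)J_q(y)\,d(F_q^2)(y).$$

Thus $X\le L\sum_{p,q}(q_2-p_2)\nu(p,q)$. This is always at most $CL^2$, and by (4.5) it is at most $KL$ w.o.p.

*Proof of* (c). Consider the pairs with $q_1>x$ and $q_1-p_1\le K$. Since $x\ge K$, they have $p\ne0$, and we apply the Mecke formula to $p$.

Adding $p$ to $\omega$ leaves $J_q$ unchanged and does not decrease $uv$. After the addition, $\mu\{p_2\}\le\beta F_q(p_2)$ and $\mu[0,p_2]\le(1+\beta)F_q(p_2)$, where $F_q$ is computed before the addition. The first inequality in (4.4) therefore gives

$$E\,\nu(q_1>x,\ q_1-p_1\le K)\le2\lambda\beta(1+\beta)K\,E\Big[\frac1{uv}\sum_{q_1>x}\int J_qF_q^2\,dy\Big]\le\frac{CK}xEX.$$

Together with (4.3) and (4.5), this proves (c).

*Proof of* (a). Regard $U=E\Psi(D)$ as a function of the two corners $z^\pm$. It is smooth, as one sees by conditioning on the numbers of points in the intersection of the two rectangles and in their two differences. When both sizes are fixed, $U$ depends only on the difference of the tilts. Hence

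$$\frac12\frac{dU}{d\theta}=z_1^+\frac{\partial U}{\partial z_1^+}-z_2^+\frac{\partial U}{\partial z_2^+}.\tag{4.6}$$

If a point $(x,y)$ is added to $\omega$, the pair $P_0=(u,v)$ becomes

$$P(x,y)=P_0+\beta F(x,y)G(x,y).$$

This is a step function of each variable. On the plane of values $(\xi_1,\xi_2)$ of $P$, consider the one-form

$$\alpha=\Psi'\Big(\log\frac{\xi_2}{\xi_1}\Big)\frac{d\xi_2}{\xi_2},\qquad d\alpha=-\frac{\Psi''(\log(\xi_2/\xi_1))}{\xi_1\xi_2}\,d\xi_1\wedge d\xi_2.$$

With all integrals of $\alpha$ taken along straight segments, put

$$I_1=\lambda E\int_0^\infty\sum_{x>0}x\int_{P(x-,y)}^{P(x+,y)}\alpha\;dy,\qquad I_2=\lambda E\int_0^\infty\sum_{y>0}y\int_{P(x,y-)}^{P(x,y+)}\alpha\;dx.$$

The integrands have bounded support and are bounded by a polynomial in the number of points. So all the rearrangements below are justified. We evaluate $I_2-I_1$ in two ways.

First consider the jumps in $I_1$ at abscissae of points of $\omega$. By the Mecke formula, their contribution is an integral over two added points $(x,y)$ and $(x,y')$. The segment joins the two values of $(u,v)$ obtained from the two ways of breaking the tie between their abscissae. Interchanging $y$ and $y'$ reverses the segment, so this contribution vanishes.

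At $x=z_1^-$, the coordinate $\xi_2$ is constant, so the integral of $\alpha$ is zero. At $x=z_1^+$, the coordinate $\xi_1$ is constant. There the integral of $\alpha$ is the change in $\Psi(D)$ as the added point leaves $(0,z^+)$. It follows that $I_1=-z_1^+\,\partial U/\partial z_1^+$. In the same way, $I_2=-z_2^+\,\partial U/\partial z_2^+$. By (4.6),

$$\frac{dU}{d\theta}=2(I_2-I_1).\tag{4.7}$$

For the second evaluation, let $\Phi(x,y)=\int_{P_0}^{P(x,y)}\alpha$. By Stokes' theorem,

$$\int_{P(x-,y)}^{P(x+,y)}\alpha=\Phi(x+,y)-\Phi(x-,y)+\iint_\triangle d\alpha,$$

where $\triangle$ is the oriented triangle with vertices $P_0$, $P(x-,y)$, $P(x+,y)$. After summation by parts, the terms in $\Phi$ contribute $-\lambda E\iint\Phi\,dx\,dy$ to $I_1$. They make the same contribution to $I_2$, and so they cancel in (4.7).

The triangle is degenerate unless $x=q_1$ and $y<q_2$ for some $q\in\mathcal P$. In that case we call it $\triangle_q(y)$. By (4.1), its signed area is

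$$\tfrac12\beta^2F_q(y)^2J_q(y)\ge0.$$

Reflection in the diagonal interchanges $z^-$ and $z^+$. It therefore carries the triangles of $I_1$ to those of $I_2$ and reverses their orientation. Since $\Psi$ is even, we arrive at the identity

$$\frac d{d\theta}E\Psi(D)=4\lambda E\sum_{q\in\mathcal P}q_1\int_0^{q_2}\iint_{\triangle_q(y)}\frac{\Psi''(\log(\xi_2/\xi_1))}{\xi_1\xi_2}\,d\xi_1\,d\xi_2\,dy.\tag{4.8}$$

By (2.3), every triangle lies in $[u,(1+\beta)u]\times[v,(1+\beta)v]$. On this set, the integrand in (4.8) is within constant factors of $\Psi''(D)/(uv)$. Since $\lambda\beta^2=e^{2b}/\lambda$, part (a) follows from the definition of $X$. □
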